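\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,booktabs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ha}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\ep}{\varepsilon}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\Ad}{\operatorname{Ad}}
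\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title[Compact locally homogeneous manifolds]{Compact manifolds locally modelled on homogeneous spaces with isotropy of real rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Many obstructions to compact Clifford--Klein forms are not known to apply to compact manifolds that are only locally modelled on $G/H$, because such manifolds are not known to be complete. We give a method for proving completeness when $H$ has real rank one and a single positive weight on $\g/\h$, and apply it twice. We show that no compact manifold is locally modelled on $\SO_0(p+r,1)/\SO_0(p,1)$, $\SU(p+r,1)/\SU(p,1)$ or $\Sp(p+r,1)/\Sp(p,1)$ $(p\geq2,\ r\geq1)$. We also prove the Markus conjecture for every linear holonomy group contained in a rank-one group with a single positive weight. The discompacity may be arbitrarily large, and nothing is assumed about the developing map.
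\end{abstract}

\maketitle

\section{Introduction}

\subsection{The existence problem without completeness}

Let $G$ be a Lie group and $H$ a closed subgroup. A manifold $M$ is \emph{locally modelled} on $G/H$ if it has an atlas with values in $G/H$ whose transition maps are locally given by elements of $G$. It then has a developing map $\dev:\tM\to G/H$, a local diffeomorphism equivariant under a holonomy homomorphism $\pi_1(M)\to G$. We say that $M$ is \emph{complete} if $\dev$ is a covering map. If $G/H$ is simply connected, a complete $M$ is a Clifford--Klein form.

The known obstructions to compact Clifford--Klein forms are of two kinds. Those of \cite{KO90}, \cite{BL92}, \cite{LMZ95} and \cite{Mor15} apply to all compact manifolds locally modelled on $G/H$. The Calabi--Markus phenomenon \cite{CM62}, \cite{Kob89} and the obstructions of \cite{Mor17}, \cite{ThoV}, \cite{KT24} and \cite{KMT26} use a proper action on the whole of $G/H$. Morita \cite[Rem.~1.2]{Mor17} asked whether his obstruction holds for manifolds that are only locally modelled on $G/H$.

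The answer is positive whenever compactness implies completeness. For affine manifolds with parallel volume this implication is the Markus conjecture. Carri\`ere \cite{Car89} proved it when the linear holonomy has \emph{discompacity} at most one, that is, contracts at most one direction, and Klingler \cite{Kli96} treated Lorentzian manifolds of constant curvature. Their proofs show that $\tM$ is convex. This reasoning is unavailable when several directions are contracted, because $\tM$ may then wind around its boundary.

\subsection{Main results}

\begin{thm}\label{thm:A}
Let $p\geq2$ and $r\geq1$, and let $(G,H_0)$ be one of
\[
(\SO_0(p+r,1),\SO_0(p,1)),\quad (\SU(p+r,1),\SU(p,1)),\quad (\Sp(p+r,1),\Sp(p,1)).
\]
Let $H$ be the product of $H_0$ and a connected compact subgroup of $G$ centralizing $H_0$. Then no compact manifold is locally modelled on $G/H$.
\end{thm}

\begin{thm}\label{thm:B}
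Let $V$ be a finite-dimensional real vector space. Let $H\subset\GL(V)$ be the product of a connected simple Lie group $H_0$ of real rank one and a connected compact group centralizing $H_0$. Assume that a Cartan subspace of $H_0$ has only one positive weight on $V$, of any multiplicity. Then every compact affine manifold with linear holonomy in $H$ is complete.
\end{thm}

The key to both proofs is Proposition~\ref{prop:extremal}. Among the pairs of boundary points of $\tM$ in a horospherical slice, we look for those closest to colliding. We show that such pairs can be joined by almost straight paths, and that moving the slice brings them closer still.

\subsection{New examples}

Theorem~\ref{thm:A} answers Morita's question for the symmetric spaces
\[
\SO_0(p+r,q)/(\SO_0(p,q)\times\SO(r))
\]
of \cite[Table~1]{Mor17} with $q=1$; the case $p=1$ is in \cite{Mor15}. Theorem~\ref{thm:B} applies to the representations in Table~\ref{table}, and to sums of representations with the same positive weight (see Section~\ref{sec:ex}).

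\begin{table}[h]
\begin{tabular}{lll}\toprule
$H_0$ (up to covering) & $V$ & Discompacity\\ \midrule
$\SO_0(n,1)$ & $\Lambda^j\R^{n,1}$ \ $(1\leq j\leq n)$ & $\binom{n-1}{j-1}$\\[2pt]
$\Spin_0(n,1)$ & a spinor module & $\frac12\dim V$\\[2pt]
$\SU(n,1)$ & $\Lambda^j\C^{n,1}$ \ $(1\leq j\leq n)$ & $2\binom{n-1}{j-1}$\\[2pt]
$\Sp(n,1)$ & $\Ha^{n,1}$ & $4$\\ \bottomrule
\end{tabular}
\medskip
\caption{Linear holonomies to which Theorem~\ref{thm:B} applies}\label{table}
\end{table}

\begin{rem}
The closest earlier results that we know are the following.
\begin{itemize}
\item \textbf{Carri\`ere \cite{Car89}:} Theorem~\ref{thm:B} when the positive weight has multiplicity one.
\item \textbf{Klingler \cite{Kli96}:} Theorem~\ref{thm:A} for $\SO_0(p+1,1)/\SO_0(p,1)$. Completeness of compact locally symmetric Lorentzian manifolds is proved by Allout \cite{All26}.
\item \textbf{Morita \cite{Mor15}:} Theorem~\ref{thm:A} for $G=\SO_0(p+r,1)$ and $p$ odd.
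\item \textbf{Tholozan \cite{ThoC}:} completeness for linear holonomy in $\mathrm{U}(n,1)$ or $\SO(3,\C)$, and for rank-one group manifolds, assuming that $M$ is \emph{Kleinian}, that is, a quotient of an open subset of the model.
\item \textbf{Diaf--Galiay--Hanounah \cite{DGHa}, \cite{DGHb}:} the Kleinian Markus conjecture for linear holonomy in $\SO(2,2)$ or in a semisimple group of real rank one. As noted in \cite{DGHb}, the rank-one case of the Markus conjecture was also raised by Kapovich.
\end{itemize}
\end{rem}

\begin{rem}
The estimates of Section~\ref{sec:prelim} are a quantitative form of Carri\`ere's method of degenerating ellipsoids. The proof of Lemma~\ref{lem:fried} is Fried's argument for similarity manifolds \cite{Fri80}. The concluding volume arguments follow ideas of Goldman--Hirsch \cite{GH86} and Klingler \cite{Kli96}. Section~\ref{sec:extremal} is, to our knowledge, new.
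\end{rem}

\begin{rem}
We do not answer Morita's question in general, nor do we settle the whole rank-one case of the Markus conjecture. Our argument needs an invariant conformal structure on the contracted directions. It says nothing when $H$ has higher rank or has two positive weights on $\g/\h$.
\end{rem}

\subsection{Outline of the paper}

Section~\ref{sec:prelim} introduces slices and shows that their boundary points persist under deformation. Section~\ref{sec:extremal} constructs extremal pairs of boundary points. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Sections~\ref{sec:A} and~\ref{sec:B}. Section~\ref{sec:ex} gives examples.

\section{Preliminaries on slices}\label{sec:prelim}

\subsection{Notation}

We treat both theorems together. For Theorem~\ref{thm:B} we put $G=V\rtimes H$, so that $G/H=V$.

Fix an Iwasawa decomposition $H=NAK$, where $K$ is maximal compact and $A=\{a_t=\exp((\log t)Z):t>0\}$. We normalize $Z$ so that its eigenvalues on $\g/\h$ lie in $\{-1,0,1\}$, with $1$ occurring. Its eigenvalues on $\g$ are then integers between $-2$ and $2$. Write
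\[
\g=\bigoplus_j\g_j,\qquad \uu=\bigoplus_{j>0}\g_j,\qquad \q=\bigoplus_{j\leq0}\g_j,\qquad U=\exp\uu\supset N .
\]
Let $Q$ be the following group with Lie algebra $\q$.
\begin{itemize}
\item In Theorem~\ref{thm:A}, $Q$ is the parabolic subgroup opposite to $U$.
\item In Theorem~\ref{thm:B}, write $V=V_{-1}\oplus V_0\oplus V_1$. Then $U=V_1\times N$ and $Q=V_{\leq0}\rtimes P^-$, where $P^-$ is the parabolic subgroup of $H$ opposite to $N$.
\end{itemize}
In both cases $U$ is an open subset of $G/Q$. We write $w*u$ for the resulting partial action of $w\in G$ on $u\in U$.

The group $N$ is normal in $U$, and $E=U/N$ is a vector group on which conjugation by $a_t$ is multiplication by $t$. Let $z:U\to E$ be the projection. We fix a Euclidean norm on $E$ invariant under the centralizer of $A$ in $K$. A function $\nu$ on $U$ is \emph{homogeneous} if $\nu(a_tua_t^{-1})=t\,\nu(u)$. Let $\|\cdot\|$ be a continuous nonnegative homogeneous function vanishing only at $1$.

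\subsection{Frames}

Let $M$ be a compact connected manifold locally modelled on $G/H$, and put $\Gamma=\pi_1(M)$. The space of \emph{frames}
\[
\cP=\{(m,g)\in\tM\times G:\dev(m)=gH\}
\]
is a connected principal $H$-bundle over $\tM$. The second projection, also written $\dev:\cP\to G$, is a local diffeomorphism. Hence left-invariant vector fields lift to $\cP$. For a frame $F$ and $w\in G$ near $1$, we write $Fw$ for the nearby frame with $\dev(Fw)=\dev(F)w$. We keep this notation for the continuation along a path, whenever it exists.

Choose a $\Gamma$-invariant principal $K$-subbundle $\cP_0\subset\cP$. Since $\Gamma\backslash\cP_0$ is compact, there are a ball $W$ about $1$ in $G$ and a compact set $C_0\subset H$ such that
\begin{equation}\label{eq:W}
Fw\text{ is defined and lies in }\cP_0C_0\qquad(F\in\cP_0,\ w\in W).
\end{equation}

\subsection{Slices and their boundaries}

Let $g\in G$ and let $\cL$ be a connected component of $\dev^{-1}(gU)\subset\cP$. We call $S=\cL/N$, together with $g$, a \emph{slice}. Every $m\in S$ has a unique representative $F(m)\in\cL$ such that $F(m)a_{h(m)}\in\cP_0$ for some $h(m)>0$, and $h(m)$ is also unique. Put
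\[
c(m)=g^{-1}\dev F(m)\in U,\qquad b(m)=z(c(m))\in E .
\]
The map $b:S\to E$ is a local diffeomorphism.

Slices can be renormalized in two ways. Replacing $g$ by $gu$, with $u\in U$, replaces $c$ by $u^{-1}c$. Replacing $(\cL,g)$ by $(\cL a_t,ga_t)$ replaces $(c,b,h)$ by $(a_t^{-1}ca_t,\,b/t,\,h/t)$.

Give $S$ the Euclidean path metric $d$ induced by $b$. Let $\overline S$ be the completion and $\partial S=\overline S\smallsetminus S$ the \emph{boundary}. A convex subset of $E$ \emph{lifts} if $b$ has a continuous section over it. Two such lifts with a common point agree over the intersection of the two convex sets.

Put $\rho(m)=d(m,\partial S)\in(0,\infty]$. This is the radius of the largest open ball about $b(m)$ that lifts through $m$. If it is finite, some radius of this ball converges to a point of $\partial S$, which we call a \emph{nearest boundary point} of $m$.

A frame $F$ lies on a slice $S_F$ with $g=\dev F$. This slice has a base point $o_F=FN$, with $b(o_F)=0$. We put $\rho(F)=\rho(o_F)$.

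\begin{lem}\label{lem:estimates}
There is a constant $C$ such that the following hold on every slice.
\begin{enumerate}
\item[(1)] $h\leq C\rho$ and $|dh|\leq C|db|$. The $\g_j$-component of $c^{-1}dc$ has norm at most $Ch^{j-1}|db|$.
\item[(2)] The functions $c$ and $h$ extend continuously to $\overline S$, with $h=0$ on $\partial S$. Moreover,
\[
\|c(p)^{-1}c(m)\|\leq C\,d(p,m)\qquad(p\in\partial S,\ m\in\overline S).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{eq:W}, the frame $F(m)\,a_hua_h^{-1}$ is defined for all $u$ in a fixed neighbourhood of $1$ in $U$. Thus $h\leq C\rho$.

The map $m\mapsto F(m)a_{h(m)}$ takes values in $\cP_0$. Its logarithmic derivative is
\[
\xi=\Ad(a_h)^{-1}(c^{-1}dc)+\frac{dh}{h}Z\in\uu\oplus\R Z .
\]
By compactness of $\Gamma\backslash\cP_0$, vectors tangent to $\cP_0$ satisfy $|\xi\bmod\kk|\leq C|\xi\bmod\h|$. Here $(\uu\oplus\R Z)\cap\kk=0$, and $|\xi\bmod\h|$ is comparable to $|db|/h$. Therefore $|\xi|\leq C|db|/h$, which gives the other two estimates.

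(2) By (1), $c$ and $h$ are Lipschitz along paths of finite length, so they extend to $\overline S$. We have $h=0$ on $\partial S$ because $h\leq C\rho$. To prove the inequality, renormalize so that $c(p)=1$ and $d(p,m)=1$. Along a path of length at most $2$ from $p$ to $m$ we have $h\leq2C$. By (1), $c(m)$ lies in a fixed compact set.
\end{proof}

We shall often use the following consequence. Along a path of length at most $R$ that starts at a point where $\|c\|\leq R$ and $h\leq R$, the functions $c$ and $h$ are bounded and Lipschitz, with constants depending only on $R$.

\subsection{Deformation of slices}

\begin{lem}\label{lem:deform}
Let $B\subset U$ be compact and $R>0$. There is a ball $W'$ about $1$ in $G$ with the following property. Let $(S,g)$ be a slice and $\Sigma\subset S$ a connected set on which $c\in B$ and $h\leq R$. Then for $w\in W'$ there are a slice $(S_w,gw)$ and a map $\Sigma\to S_w$, $m\mapsto m_w$, continuous in $(m,w)$ as a map to $\cP/N$, such that $m_1=m$ and
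\[
b(m_w)=z(w^{-1}*c(m)).
\]
If a path $\sigma$ of finite length in $\Sigma$ converges to $p\in\partial S$, then $\sigma_w$ converges to a point $p_w\in\partial S_w$, and $c(p_w)=w^{-1}*c(p)$.
\end{lem}

\begin{proof}
For $m\in\Sigma$ write $c=c(m)$, $h=h(m)$, and put $y=c^{-1}w\,(w^{-1}*c)$. This element lies in $Q$ and tends to $1$ with $w$, uniformly in $c\in B$. The eigenvalues of $\Ad(a_h)^{-1}$ on $\q$ are $1$, $h$ and $h^2$, so they are bounded. Hence $a_h^{-1}ya_h\in W$ if $W'$ is small. By \eqref{eq:W}, the frame
\[
F(m)y=(F(m)a_h)\,(a_h^{-1}ya_h)\,a_h^{-1}
\]
is defined. Its development is $gw\,(w^{-1}*c)$. As $\Sigma$ is connected, all these frames lie in one component of $\dev^{-1}(gwU)$. Let $m_w$ be the class of $F(m)y$ modulo $N$.

Again by \eqref{eq:W}, $F(m)ya_h\in\cP_0C_0$. It follows that $h(m_w)\leq Ch(m)$ and $\|(w^{-1}*c(m))^{-1}c(m_w)\|\leq Ch(m)$.

The path $\sigma_w$ has finite length because $c\circ\sigma$ does. Along it $h$ tends to $0$, so its limit is not in $S_w$. The last estimate gives the value of $c(p_w)$.
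\end{proof}

If $\Sigma$ contains $o_F$ and $w$ is small, then $S_w=S_{Fw}$. Moreover, the distance from $(o_F)_w$ to $o_{Fw}$ tends to $0$ as $w\to1$.

\begin{lem}\label{lem:rho}
\begin{enumerate}
\item[(1)] The function $\rho:\cP\to(0,\infty]$ is continuous. If $p$ is a nearest boundary point of $o_F$ and $w$ is close to $1$, then $S_{Fw}$ has a boundary point where $c=w^{-1}*c(p)$.
\item[(2)] For each $R$ there is a ball $W_R$ about $1$ in $G$ such that $Fw$ is defined for all $w\in W_R$ whenever $\rho(F)\geq1$, $h(o_F)\leq R$ and $\|c(o_F)\|\leq R$.
\item[(3)] If $\rho=\infty$ everywhere, then $M$ is complete.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Lower semicontinuity holds because closed balls are compact. For the rest, apply Lemma~\ref{lem:deform} to the radius $\sigma$ from $o_F$ to $p$. The length of $\sigma_w$ tends to $\rho(F)$ as $w\to1$.

(2) Apply Lemma~\ref{lem:deform} to the open unit ball about $o_F$, on which $c$ is bounded and Lipschitz. If $W_R$ is small, the function $m\mapsto b(m_w)-b(m)$ has supremum and Lipschitz constant at most $1/4$. So there is a unique $m(w)$ in this ball with $b(m(w)_w)=0$, and it depends continuously on $w$. The frame above $m(w)_w$ with development $\dev(F)w$ is $Fw$.

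(3) For any $F$ and all large $t$, the frame $Fa_t$ satisfies the hypotheses of (2) with $R=1$. Since $\g_0$ commutes with $A$, the flows of $\g_0$ are defined for a time independent of $F$, hence for all times. The flows of $\uu$ are complete because $\rho=\infty$. So are those of $\bigoplus_{j<0}\g_j$, which is conjugate to $\uu$ under $K$. Thus $Fw$ is defined for all $F$ and all $w$ in a fixed neighbourhood of $1$, and $\dev$ is a covering map.
\end{proof}

\section{Extremal pairs of boundary points}\label{sec:extremal}

\subsection{Straightening}

A shortest path between two boundary points may bend infinitely often. The next lemma replaces it by a finite chain that is straight on average.

\begin{lem}\label{lem:chain}
Let $S$ be a slice, $p,q\in\partial S$ and $\ep>0$. There are points $p=p_0,p_1,\dots,p_k=q$ in $\partial S$ such that
\[
\sum_id(p_{i-1},p_i)\leq d(p,q)+\ep,\qquad \sum_i|b(p_i)-b(p_{i-1})|\geq d(p,q)-\ep .
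\]
\end{lem}

\begin{proof}
Fix $\ep'>0$ and $L\geq1$. Choose $p',q'\in S$ within $\ep'$ of $p,q$. For small $r>0$, let $l_r$ be the infimum of the lengths of paths from $p'$ to $q'$ in $\{\rho\geq r\}$. As $r\to0$, the number $l_r$ decreases to $d(p',q')$. The set $\{\rho\geq r\}$ is complete and locally compact, so the infimum is attained by a path $\sigma$, which we parametrize by arc length. It is straight wherever $\rho>r$.

Choose a maximal set of parameters in $[Lr,\,l_r-Lr]$ at which $\rho=r$ and which are at least $Lr$ apart. Cut $\sigma$ at these parameters. There are at most $l_r/(Lr)$ cuts.

Consider a piece of length $l$, and let $\beta$ be the distance in $E$ between the images of its ends. By maximality, the piece is straight except within $Lr$ of its ends. Hence $l-\beta\leq4Lr$. If $l\geq L^2r$, this gives $l-\beta\leq4l/L$.

If $l<L^2r$, let $\chi$ be the affine parametrization of the chord, and put $\theta=1/(2L^2)$. The path $(1-\theta)\,b\circ\sigma+\theta\chi$ stays within $r/2$ of $b\circ\sigma$. It therefore lifts to a path in $\{\rho\geq r/2\}$ with the same ends as the piece. Its length is at most $l-\theta(l-\beta)$. Modifying all the short pieces in this way, we obtain
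\[
\sum_{\text{short}}(l-\beta)\leq2L^2(l_r-l_{r/2}).
\]
The sum of all the chords is thus at least $l_r-4l_r/L-2L^2(l_r-l_{r/2})$.

Now replace each cut point by a nearest boundary point, which is at distance $r$, and replace $p',q'$ by $p,q$. The sum of the distances and the sum of the chords each change by at most $2l_r/L+2\ep'$. It remains to take $\ep'$ small, $L$ large, and then $r$ small.
\end{proof}

\subsection{A stationarity condition}

A \emph{gauge} is a continuous homogeneous function $\nu:U\to[0,\infty)$ such that $\nu(uu')\leq\nu(u)+\nu(u')$.

\begin{prop}\label{prop:extremal}
Let $\nu$ be a gauge. Suppose that some slice has boundary points $p,q$ with $\nu(c(p)^{-1}c(q))>0$. Then there are $\Lambda>0$ and $u\in U$, with $|z(u)|=1$ and $\nu(u)=\Lambda$, such that for every $Y\in\q$,
\begin{equation}\label{eq:stationary}
\nu(e^{tY}*u)\leq\Lambda\,|z(e^{tY}*u)|+O(t^2)\qquad(t\to0).
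\end{equation}
\end{prop}

\begin{proof}
Put
\[
\Lambda=\sup\frac{\nu(c(p)^{-1}c(q))}{d(p,q)},
\]
the supremum being taken over all slices and all pairs of distinct boundary points. It is positive by assumption and finite by Lemma~\ref{lem:estimates}~(2). The ratio is unchanged by renormalization.

We first find almost extremal pairs that are almost straight. Take a pair with $d(p,q)=1$ and ratio at least $\Lambda-\ep$, and a chain as in Lemma~\ref{lem:chain}. Write
\[
d_i=d(p_{i-1},p_i),\qquad\nu_i=\nu(c(p_{i-1})^{-1}c(p_i)),\qquad\beta_i=|b(p_i)-b(p_{i-1})| .
\]
The numbers $\Lambda d_i-\nu_i$ and $d_i-\beta_i$ are nonnegative. By subadditivity of $\nu$, their total is at most $(\Lambda+3)\ep$. Since $\sum d_i\geq1$, there is an $i$ with $d_i>0$ and
\[
(\Lambda d_i-\nu_i)+(d_i-\beta_i)\leq(\Lambda+3)\ep\,d_i .
\]

Let $\ep\to0$, renormalize, and pass to a subsequence. We obtain slices $S_k$ and paths $\sigma_k:[0,1]\to\overline{S_k}$ with ends in $\partial S_k$ and interiors in $S_k$, with the following properties. The speed of $\sigma_k$ is a constant $l_k\to1$. The paths $c_k=c\circ\sigma_k$ satisfy $c_k(0)=1$ and $c_k(1)\to u$, where $|z(u)|=1$ and $\nu(u)=\Lambda$.

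By Lemma~\ref{lem:estimates}, the $c_k$ are uniformly bounded and uniformly Lipschitz, and $h$ is uniformly bounded on the $\sigma_k$. The paths $b_k=z\circ c_k$ satisfy
\begin{equation}\label{eq:L2}
\int_0^1|b_k'-b_k(1)|^2\,ds=l_k^2-|b_k(1)|^2\longrightarrow0 .
\end{equation}

Fix $Y\in\q$ and expand $z(e^{tY}*v)=z(v)+t\zeta(v)+t^2\eta(t,v)$. The functions $\zeta$ and $\eta$ are smooth, and $\zeta(1)=0$ because $Q$ fixes $1\in U$. Apply Lemma~\ref{lem:deform} to $\sigma_k$ with $w=e^{-tY}$; the allowed range of $t$ does not depend on $k$. The deformed path joins two boundary points of a slice, at which $c$ equals $1$ and $e^{tY}*c_k(1)$. Its length is at most
\[
\int_0^1|b_k'+t(\zeta\circ c_k)'|\,ds+Ct^2\leq l_k+\frac t{l_k}\int_0^1\langle b_k',(\zeta\circ c_k)'\rangle\,ds+C't^2,
\]
with $C$ and $C'$ independent of $k$. By \eqref{eq:L2}, the last integral tends to $\langle z(u),\zeta(u)\rangle$. The definition of $\Lambda$ now gives
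\[
\nu(e^{tY}*u)\leq\Lambda\bigl(1+t\langle z(u),\zeta(u)\rangle+C't^2\bigr).
\]
Since $|z(e^{tY}*u)|=1+t\langle z(u),\zeta(u)\rangle+O(t^2)$, this is \eqref{eq:stationary}.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:A}

Let $\F=\R$, $\C$ or $\Ha$ according to the case. Let $X$ be the hyperbolic space of $G$, and $X'\subset X$ the $\F$-hyperbolic subspace of dimension $p$ preserved by $H$. We have
\[
G/Q=\partial X=U\cup\{\infty\},\qquad \partial X'=N\cup\{\infty\}.
\]
The group $U$ is $\F^{p-1}\times\F^r\times\operatorname{Im}\F$ as a set. The projections $x:U\to\F^{p-1}$ and $z:U\to\F^r=E$ are homomorphisms. Recall that $G$ acts transitively on pairs of distinct points of $\partial X$.

Suppose that a compact manifold $M$ is locally modelled on $G/H$. The space $G/H$ is simply connected and noncompact, and $G$ and $H$ have the same real rank. By the Calabi--Markus phenomenon \cite[Cor.~4.4]{Kob89}, only finite groups act properly discontinuously on $G/H$. So $M$ is not complete, and by Lemma~\ref{lem:rho}~(3) some slice has nonempty boundary.

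\begin{lem}\label{lem:single}
The function $c$ is constant on the boundary of every slice.
\end{lem}

\begin{proof}
We first show that $x\circ c$ is constant there. Otherwise Proposition~\ref{prop:extremal} applies to the gauge $\nu=|x|$. It gives a point $u$ with $|x(u)|=\Lambda|z(u)|>0$. The $Q$-orbit of $u$ is open, so \eqref{eq:stationary} shows that $u$ is a critical point of $|x|-\Lambda|z|$. This is impossible, since $x$ and $z$ are independent coordinates.

Now let $e,e'$ be boundary points of a slice with $c(e)\neq c(e')$. The $G$-orbit of the pair $(c(e),c(e'))$ is open, and $p\geq2$. Hence there are $w$ arbitrarily close to $1$ with $x(w^{-1}*c(e))\neq x(w^{-1}*c(e'))$. Applying Lemma~\ref{lem:deform} to a path from $e$ to $e'$, we contradict the first step.
\end{proof}

If $\rho(F)<\infty$, put $\tau(F)=\dev(F)\,c(e)\,Q\in\partial X$, where $e$ is any boundary point of $S_F$. By Lemmas~\ref{lem:rho}~(1) and~\ref{lem:single}, $\tau$ is locally constant on the open set $\{\rho<\infty\}$. Moreover,
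\begin{equation}\label{eq:rho}
\rho(F)=|z(\dev(F)^{-1}\tau(F))| .
\end{equation}

Let $\Omega$ be a connected component of $\{\rho<\infty\}$, and $\tau$ the value taken on it. The set
\[
\cP_\tau=\{F\in\cP:\dev(F)^{-1}\tau\neq\infty\}
\]
is the complement of a closed submanifold of codimension $\dim U\geq2$. It is therefore connected and dense. It contains $\Omega$ as an open subset. By \eqref{eq:rho} and the continuity of $\rho$, this subset is also closed. Hence $\Omega=\cP_\tau$.

In particular $\Omega$ is the only component, so the holonomy fixes $\tau$. Since $\rho$ never vanishes, \eqref{eq:rho} shows that $\dev(F)^{-1}\tau\notin N$ for every frame $F$. As $H$ is transitive on $\partial X'$, we conclude that $\dev(\tM)$ is contained in
\[
\mathcal O=\{gH\in G/H:\tau\notin\partial(gX')\}.
\]

For $gH\in\mathcal O$, the Busemann function of $\tau$ has a unique minimum on $gX'$. The ray from this point to $\tau$ is orthogonal to $gX'$. Move $gH$ by the transvections along this ray, at unit speed. This defines a smooth flow $\varphi_t$ on $\mathcal O$, commuting with the stabilizer $P$ of $\tau$ in $G$.

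We compute the effect of $\varphi_t$ on the invariant volume. Let $H^+$ be the full stabilizer of $X'$ in $G$, so that $H^+/H$ is compact. The image of $\mathcal O$ in $G/H^+$ is a single $P$-orbit with compact stabilizer. On this orbit, the invariant volume is the image of a left Haar measure of $P$. The flow is right multiplication by a split Cartan subgroup of $P$, on which the modular function of $P$ is nontrivial. It therefore multiplies the volume by $e^{\kappa t}$, with $\kappa\neq0$. The same holds on $\mathcal O$, because $\varphi_t$ maps each fibre of $G/H\to G/H^+$ to another by an element of $G$.

The generator of $\varphi_t$ thus induces a vector field of constant nonzero divergence on the compact manifold $M$. This contradicts Stokes' theorem, and proves Theorem~\ref{thm:A}. \qed

\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}

We write elements of $U=V_1\times N$ as $(v,n)$, so that $E=V_1$ and $z(v,n)=v$. Let $\pr_1:V\to V_1$ be the projection along $V_{\leq0}$. Since $N$ acts trivially on $V_1$, a translation $w\in V$ acts on $U$ by
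\begin{equation}\label{eq:translation}
w*(v,n)=(v+\pr_1(n^{-1}w),\,n).
\end{equation}
The Bruhat decomposition of $H$ has two cells, and the nontrivial element of the Weyl group maps $V_{\leq0}$ to $V_{\geq0}$. Hence
\begin{equation}\label{eq:transverse}
V_{\leq0}+gV_{\leq0}=V\qquad(g\in H\smallsetminus P^-).
\end{equation}

Suppose that $M$ is not complete. We shall show that it has zero volume.

\subsection{The boundary is parallel}

\begin{lem}\label{lem:parallel}
The $N$-component of $c$ is constant on the boundary of every slice.
\end{lem}

\begin{proof}
There is a continuous homogeneous subadditive function on $N$ that vanishes only at $1$ (see \cite{HS90}). Composing it with $U\to N$, we obtain a gauge $\nu$.

If the lemma fails, Proposition~\ref{prop:extremal} gives $u=(v,n)$ with $|v|=1$ and $n\neq1$. By \eqref{eq:transverse}, there is $Y\in V_{\leq0}$ with $\pr_1(n^{-1}Y)=-v$. By \eqref{eq:translation}, the inequality \eqref{eq:stationary} reads $\Lambda\leq\Lambda(1-t)+O(t^2)$. This is false for small $t>0$.
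\end{proof}

We identify $\cP$ with $\tM\times H$. By Lemma~\ref{lem:rho}~(3), some frame has finite $\rho$. Multiplying it by an element of $N$, we may assume that the boundary of its slice has $N$-component $1$. Composing $\dev$ with an element of $H$, we may assume that the frame is of the form $(m_0,1)$.

For $m\in\tM$, write $\rho(m)$ for the value of $\rho$ at the frame $(m,1)$. The slice of this frame is the leaf through $m$ of the foliation parallel to $V_1$.

\begin{lem}\label{lem:leaves}
The function $\rho$ is finite on $\tM$, and the translations in $V_{\leq0}$ lift to an action on $\tM$.
\end{lem}

\begin{proof}
Let $\Omega$ be the set of $m$ with $\rho(m)<\infty$ whose slice has a boundary with $N$-component $1$. By Lemmas~\ref{lem:rho}~(1) and~\ref{lem:parallel} and by \eqref{eq:translation}, it is open and closed in $\{\rho<\infty\}$. It contains $m_0$.

Let $m\in\Omega$, and let $\sigma:[0,1)\to S$ be a radius ending at a nearest boundary point. We have $c(\sigma(s))=(sv,n(s))$, where $|v|=\rho(m)$, the path $n$ is Lipschitz, and $n(1)=1$. For small $w\in V_{\leq0}$, the deformed path $\sigma_w$ starts close to $m+w$ and satisfies
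\[
|b(\sigma_w(s))|=|sv-\pr_1(n(s)^{-1}w)|\leq s|v|+C|w|(1-s)\leq|v| .
\]
It converges to a boundary point, so the closed ball of radius $|v|$ about $m+w$ does not lift. Hence $\rho(m+w)\leq\rho(m)$. A continuous function that has a local maximum at every point is constant on connected sets. So, in $\Omega$, the function $\rho$ is locally constant in the directions of $V_{\leq0}$.

It is also $1$-Lipschitz in the directions of $V_1$. It therefore stays bounded along any segment in $\Omega$. By continuity of $\rho$, the set $\Omega$ is closed, and so $\Omega=\tM$.

On a leaf parallel to $V_{\leq0}$, the function $\rho$ is a constant $\rho_0$. By Lemma~\ref{lem:estimates}, the values of $h$ and $\|c\|$ at the base points of the frames $(m,1)$ are at most $C\rho_0$ on this leaf. After renormalization by $a_{\rho_0}$, Lemma~\ref{lem:rho}~(2) shows that the translations in a fixed neighbourhood of $0$ in $V_{\leq0}$ are defined at every point of the leaf. Hence all of them are.
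\end{proof}

It follows that $\tM\simeq S\times V_{\leq0}$, where $S=\dev^{-1}(V_1)$. In particular $S$ is connected, so it is a single slice.

The linear holonomy is contained in $P^-$. Indeed, otherwise Lemma~\ref{lem:leaves} and \eqref{eq:transverse} would show that the translations in two subspaces spanning $V$ lift to $\tM$, and $M$ would be complete.

The group $P^-$ acts on $V/V_{\leq0}\simeq E$ by similarities. So $\Gamma$ acts on $S=\tM/V_{\leq0}$, the map $b:S\to E$ is equivariant for an action by similarities, and the translates of a compact set cover $S$.

\subsection{Projection onto the boundary}

\begin{lem}\label{lem:fried}
Let $p$ be a nearest boundary point of $m\in S$. Then the half-space
\[
\Pi=\{y\in E:\langle y-b(p),\,b(m)-b(p)\rangle>0\}
\]
lifts through $m$.
\end{lem}

\begin{proof}
Let $B$ be the lifted ball of radius $\rho(m)$ about $m$, and $e$ the unit direction of the radius ending at $p$. Take points $m_i$ on this radius converging to $p$. Choose $\gamma_i\in\Gamma$ such that, along a subsequence, $\gamma_im_i\to m_\infty\in S$ and the unit direction $e_i$ of the image of $e$ converges to some $e_\infty$. The ratio of the similarity $\gamma_i$ is $\rho(\gamma_im_i)/\rho(m_i)$, which tends to $\infty$.

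The balls $b(\gamma_iB)$ therefore converge to the half-space
\[
\Pi_\infty=\{y:\langle y-b(m_\infty),e_\infty\rangle<\rho(m_\infty)\}.
\]
So $\Pi_\infty$ lifts through $m_\infty$. For large $i$, its lift contains $\gamma_im_i$.

Hence $\gamma_i^{-1}\Pi_\infty$ lifts through $m_i$, and this lift agrees with $B$ over the common part. The outer normal of $\gamma_i^{-1}\Pi_\infty$ tends to $e$, and the distance from $b(p)$ to its boundary tends to $0$. Thus every compact subset of $\Pi$ is eventually contained in $\gamma_i^{-1}\Pi_\infty$, and $\Pi$ lifts through $m$.
\end{proof}

Let $m,m'\in S$ be close enough that each lies in the largest lifted ball about the other. Let $p,p'$ be nearest boundary points of $m,m'$. Then $b(p')\notin\Pi$, since otherwise the closed segment from $b(m')$ to $b(p')$ would lift. Thus
\[
\langle b(p')-b(p),\,b(m)-b(p)\rangle\leq0 .
\]
Adding the symmetric inequality gives
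\[
|b(p')-b(p)|^2\leq\langle b(p')-b(p),\,b(m')-b(m)\rangle .
\]
So $\pi(m)=b(p)$ is well defined, and $\pi:S\to E$ is locally $1$-Lipschitz and $\Gamma$-equivariant. It is constant along the radius from $m$ to $p$. Its differential is therefore singular wherever it exists.

\subsection{The volume of $M$}

The parallel subspace $V_{\leq0}$ defines a subbundle of $TM$. Choose a smooth complement to it. The function $\pi-b$, pulled back to $\tM$, lifts to a Lipschitz section $Y$ of this complement on $M$.

Modulo $V_{\leq0}$, the map $\dev+Y:\tM\to V$ is the composite of $\tM\to S$ and $\pi$. Its differential is thus singular almost everywhere. In terms of the flat connection $\nabla$,
\[
\det(I+\nabla Y)=0\qquad\text{almost everywhere}.
\]

On the other hand, $H$ preserves a volume form $\omega$ on $V$. For a smooth vector field $Y$ on $M$, the maps $\dev+tY$ are equivariant, so the forms $(\dev+tY)^*\omega$ descend to $M$ and are cohomologous. Hence
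\[
\int_M\det(I+\nabla Y)\,\omega=\int_M\omega .
\]
This identity extends to Lipschitz fields by smoothing and dominated convergence. We obtain $\int_M\omega=0$, which is absurd. Theorem~\ref{thm:B} is proved. \qed

\section{Examples}\label{sec:ex}

\subsection{Spaces of de Sitter type}

Taking for $H$ the identity component of the stabilizer of $\F^{p,1}$ in Theorem~\ref{thm:A}, we obtain:

\begin{cor}
For $p\geq2$ and $r\geq1$, no compact manifold is locally modelled on any of the symmetric spaces
\begin{gather*}
\SO_0(p+r,1)/(\SO_0(p,1)\times\SO(r)),\qquad \SU(p+r,1)/\mathrm{S}(\mathrm{U}(p,1)\times\mathrm{U}(r)),\\
\Sp(p+r,1)/(\Sp(p,1)\times\Sp(r)).
\end{gather*}
\end{cor}

\subsection{Affine manifolds}

On $\F^{n,1}$, a generator $Z$ of a Cartan subspace has eigenvalues $1$ and $-1$, each on an $\F$-line, and $0$ on a complement. For $\F=\R$ or $\C$, its eigenvalues on $\Lambda^j\F^{n,1}$ are therefore again in $\{-1,0,1\}$. On a spinor module of $\Spin_0(n,1)$ they are $\pm1/2$. This gives Table~\ref{table}. The hypothesis of Theorem~\ref{thm:B} is preserved under adding trivial summands, taking sums of representations with the same positive weight, and tensoring with a representation of a compact group.

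By Grunewald--Margulis \cite{GM88}, a group acting properly discontinuously and cocompactly on an affine space is virtually polycyclic if its linear part lies in a reductive group of real rank at most one. Combining this with Theorem~\ref{thm:B}, we obtain:

\begin{cor}
Let $H\subset\GL(V)$ be as in Theorem~\ref{thm:B}, for instance any group in Table~\ref{table}. Every compact affine manifold with linear holonomy in $H$ is a quotient of $V$ by a virtually polycyclic group.
\end{cor}

\end{document}
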